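# A negatively curved projective surface whose fundamental group is not residually finite

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a smooth complex projective surface with a Kähler metric of negative sectional curvature whose fundamental group is not residually finite. A Galois conjugate of this surface is not aspherical. We also find a cocompact lattice in PU(2,1) with a non-separable quasiconvex subgroup.

## 1. Introduction

Is the fundamental group of every closed Riemannian manifold of negative sectional curvature residually finite? This holds in dimension at most three, and for locally symmetric manifolds. The best previous results in the negative direction are the following.

- Mess [Me] constructed closed aspherical manifolds with non-residually finite fundamental group.
- Toledo [To] constructed smooth projective varieties with non-residually finite fundamental group. Hu and Wu [HW] recently found projective surfaces whose fundamental group is infinite and has no nontrivial finite quotient.
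- OpenAI [O1] constructed a torsion-free word-hyperbolic group that is not residually finite. Two-dimensional non-sofic examples followed [SaT, LM].

To my knowledge, none of these constructions gives a closed negatively curved Riemannian manifold. A hyperbolic group need not even be CAT(0) [O2]. We answer the question in the lowest possible dimension, with a Kähler example.

**Theorem A.** *There are a smooth complex projective surface $Y$ and a smooth curve $W\subset Y$ of genus five with these properties.*

1. *$Y$ has a Kähler metric of strictly negative sectional curvature.*
2. *The image of $\pi_1(W)$ in $\pi_1(Y)$ is infinite, and it is killed by every homomorphism from $\pi_1(Y)$ to a finite group.*
3. *Some conjugate $Y'$ of $Y$ under $\operatorname{Aut}(\mathbb C)$ is not aspherical. Its universal cover contains a compact curve.*

Thus $\pi_1(Y)$ is a hyperbolic, CAT($-1$), Kähler group that is not residually finite. By Malcev's theorem it is not linear over any field. Part 3 answers negatively Catanese's question whether a conjugate of an aspherical smooth projective variety is aspherical [Ca]. The proof is independent of [O1] and uses no congruence subgroup property. It also gives the following.

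**Theorem B.** *Some cocompact arithmetic lattice in $\mathrm{PU}(2,1)$ has a quasiconvex subgroup that is not separable.*

**Method.** We use the key idea of Stover's paper on fake projective planes [St], which builds on Serre [Se]. Galois conjugation of a ball quotient preserves its finite covers but changes its uniformization, and the change can be computed with abelian varieties.

We apply this to a ball quotient containing a small cluster of twelve geodesic curves. The cluster forces relations in the fundamental group of a branched cover. In the conjugate ball quotient the intersection points of the curves are far apart, which leaves room to put a negatively curved metric on the branched cover. The relations persist in its profinite completion.

Other borrowed ideas are Hirzebruch's covers of blown-up line arrangements [Hi], the description of geodesic divisors by homomorphisms [KR], and the smoothing of branched metrics [MS, GT, Zh]. We construct all the metrics we need.

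## 2. Curvature formulas

For a pseudo-Kähler metric $g=\partial\bar\partial\Phi$ and a Hermitian tensor $\xi=(\xi^{i\bar j})$, put
$$S_g(\xi)=\big(\Phi_{i\bar jk\bar l}-g^{p\bar q}\Phi_{ik\bar q}\Phi_{p\bar j\bar l}\big)\xi^{i\bar j}\xi^{k\bar l}.$$
If $g$ is Kähler, the sectional curvature of the plane spanned by $\operatorname{Re}u,\operatorname{Re}v$ is a negative multiple of $S_g(i(u\otimes\bar v-v\otimes\bar u))$. On a surface, these tensors satisfy $\delta(\xi):=-\det\xi\ge0$.

We call $g$ **negative** if it is Kähler and $S_g(\xi)>0$ whenever $\xi\ne0$ and $\delta(\xi)\ge0$. This is an open condition, and it implies negative sectional curvature.

Write $\xi(l,l')=\xi^{i\bar j}l_i\overline{l'_j}$ for covectors $l,l'$. Let $T$ be a Hermitian form, with $T(\xi)=T_{i\bar j}\xi^{i\bar j}$. Let $M=l_1l_2$ be a complex quadratic form, factored into linear forms. In dimension two, expansion gives
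$$B_T(\xi):=(T_{i\bar j}T_{k\bar l}+T_{i\bar l}T_{k\bar j})\xi^{i\bar j}\xi^{k\bar l}=2T(\xi)^2+2\det T\,\delta(\xi),\tag{1}$$
$$Q_M(\xi):=M_{ik}\overline{M_{jl}}\,\xi^{i\bar j}\xi^{k\bar l}=|\xi(l_1,l_2)|^2-2|\det M|\,\delta(\xi).\tag{2}$$
The metric $g_0=-\partial\bar\partial\log(1-|z|^2)$ on the ball $\mathbb B\subset\mathbb C^2$ has $S_{g_0}=B_{g_0}$.

**Lemma 1.** *Let $\pi$ be a holomorphic map from a Kähler surface with metric $g$ to a curve whose metric $g_P$ is locally $|ds|^2/(1-|s|^2)^2$. In a coordinate $\zeta$ write $g_P=G|d\zeta|^2$. Put $\Gamma_P=\partial_\zeta\log G$, $c=d(\zeta\circ\pi)$ and $M=\nabla c+\Gamma_Pc^2$. Then for $A>0$,*
$$S_{g+A\pi^*g_P}(\xi)=S_g(\xi)+2AG^2\xi(c,c)^2+\frac{Q_M(\xi)}{|c|_g^2+1/(AG)}.$$

*Proof.* This is the Gauss equation for the graph of $\pi$ in the product. The differential of its defining function $\zeta\circ\pi-\zeta$ has squared norm $|c|_g^2+1/(AG)$, and the covariant Hessian restricts to $M$. ∎

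The next lemma describes Kähler reduction along a negative direction.

**Lemma 2.** *Let $\hat g=\partial\bar\partial\mathcal K(z,\lambda)$ be pseudo-Kähler in coordinates $(z,\zeta)$, where $\lambda=\zeta+\bar\zeta$. Put $Z=\partial_\zeta$, $m=\mathcal K_\lambda$ and $N=-\hat g(Z,Z)$. Suppose $N>0$ on $\{m=-1\}$. Let $\Phi(z)$ be the critical value of $\lambda\mapsto\mathcal K+\lambda$, and let $g=\partial\bar\partial\Phi$.*

*Identify the tangent space of the $z$-space with $Z^\perp$ along $\{m=-1\}$. Then*
$$g=\hat g|_{Z^\perp},\qquad S_g=S_{\hat g}+B_T/N,\qquad\text{where }T=\partial\bar\partial m|_{Z^\perp}.$$
*The $g$-Hessian of a holomorphic function of $z$ is the restriction of its $\hat g$-Hessian.*

*Proof.* Work at $z=0$. Adding a holomorphic function of $z$ to $\zeta$ does not change $g$. We may therefore assume that the solution $\lambda(z)$ of $m=-1$ has no purely holomorphic or antiholomorphic Taylor terms of order at most two. Then $m(z,0)+1=T_{i\bar j}z^i\bar z^j+O(|z|^3)$. So at the origin the slice $\zeta=0$ is orthogonal to $Z$ and has zero second fundamental form. Completing the square in $\lambda$ gives
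$$\Phi(z)=\mathcal K(z,0)+\frac{(T_{i\bar j}z^i\bar z^j)^2}{2N}+O(|z|^5).$$
All the assertions follow. ∎

## 3. Local models

View $\mathbb B$ as the set of negative lines in a Hermitian space $(V,h)$ of signature $(2,1)$. A positive vector $x$ defines a **mirror** $H=x^\perp\subset\mathbb B$ and a linear form $\ell=h(\cdot,x)/\sqrt{h(x,x)}$. If $h(v,v)=-1$, then $|\ell(v)|=\sinh d([v],H)$. The **tube** of $H$ is the set $\{\sinh d(\cdot,H)\le1\}$.

Mirrors carry an orbifold structure of order two. Smoothness refers to the charts obtained by taking square roots of their local equations.

### 3.1. One or two mirrors

Fix a smooth cutoff $\chi$ equal to $1$ on $[0,\frac14]$ and to $0$ on $[\frac12,\infty)$. Put $u(y)=\chi(|y|^2)|y|$. For one mirror, or two crossing mirrors, consider
$$\mathcal K(v)=h(v,v)+\varepsilon\sum_iu(\ell_i(v)),\qquad v=e^\zeta(z,1).$$
Both $m$ and $m_\lambda$ equal $h(v,v)+O(\varepsilon)$. Hence, for small $\varepsilon$, each negative line meets $\{m=-1\}$ in exactly one circle, and $N=1+O(\varepsilon)$ there.

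The reduced form is $g_0+\partial\bar\partial\psi_\varepsilon$, where $\psi_\varepsilon=\Phi_\varepsilon-\Phi_0$. This function is smooth jointly in $\varepsilon$ and the point, and is supported in the tubes. For one mirror $H$ we denote it by $\psi^H_\varepsilon$. It depends only on the distance to $H$, and
$$\partial_\varepsilon\psi^H_\varepsilon|_{\varepsilon=0}=u(\sinh d(\cdot,H)).\tag{3}$$
For two mirrors, $\psi_\varepsilon=\psi_\varepsilon^{H_1}$ outside the tube of $H_2$, and symmetrically.

**Lemma 3.** *There are $\varepsilon_0,\eta>0$ such that $g_0+\partial\bar\partial\psi_\varepsilon$ is negative in both of these cases:*

- *one mirror, with $0<\varepsilon\le\varepsilon_0$;*
- *two mirrors whose unit normals satisfy $|h(x_1,x_2)|<\eta$, with $\varepsilon=\varepsilon_0$.*

*Proof.* First take one mirror or two orthogonal mirrors. Then $\mathcal K=p_1(y_1)+p_2(y_2)-|y_0|^2$, where each $p_i$ is $|y|^2$ or $|y|^2+\varepsilon u(y)$.

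Let primes denote derivatives with respect to $\log|y|^2$, and put $\Theta=p''$ and $\kappa=p'''/p''$. The metric on a factor is $\Theta|dy/y|^2$. Its $S$ on a unit tensor is $\kappa'/\Theta$, and it contributes $\kappa\Theta|dy/y|^2$ to $\partial\bar\partial m$. On a perturbed factor, for $|y|\le\frac12$,
$$\Theta=|y|^2+\frac{\varepsilon|y|}4,\qquad 1-\kappa=\frac{\varepsilon}{8|y|+2\varepsilon}\in(0,\tfrac12],\qquad\kappa'\ge0.\tag{4}$$
For $\frac14\le|y|^2\le\frac12$, both $1-\kappa$ and $\kappa'/\Theta$ are $O(\varepsilon)$. Beyond this range they vanish. In particular $(1-\kappa)\Theta=O(\varepsilon)$ everywhere.

The metric $\hat g$ has signature $(2,1)$ and $Z$ is negative, so $g$ is positive definite. On $Z^\perp$ the covectors $\omega_i=\sqrt{\Theta_i}\,dy_i/y_i$ have Gram matrix $I+(\sqrt{\Theta_i\Theta_j}/N)_{ij}$. Hence
$$g-T=\sum_i(1-\kappa_i)|\omega_i|^2\le\Big(\max_i|1-\kappa_i|+\sum_i\frac{|1-\kappa_i|\Theta_i}N\Big)g\le\big(\tfrac12+O(\varepsilon)\big)g.$$
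So $T\ge g/3$ and $B_T(\xi)\ge|\xi|_g^2/9$. A factor can contribute negatively to $S_{\hat g}$ only in the cutoff range, where its contribution is $O(\varepsilon)|\xi|_g^2$. Lemma 2 now gives a uniform positive lower bound for $S_g$ when $\varepsilon$ is small. The bound extends to the mirrors by continuity.

Now fix $\varepsilon_0$ and vary the angle slightly. In the coordinates $(\ell_1,\ell_2,y_0)$ the metric varies smoothly, and the overlap of the tubes stays in a fixed compact set. Outside the overlap the one-mirror case applies. Openness gives $\eta$. ∎

### 3.2. Five mirrors through a point

**Proposition 4.** *Let $H_1,\dots,H_5$ be distinct mirrors through $0\in\mathbb B$. Let $\widetilde{\mathbb B}$ be the blow-up at $0$, with orbifold order two along their strict transforms. Then $\widetilde{\mathbb B}$ has a negative metric that equals $g_0+\partial\bar\partial\sum_i\psi^{H_i}_{\varepsilon_0}$ outside a compact set.*

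*Proof.* The five tubes are disjoint outside a compact set. The exceptional curve $P$ is a sphere with five cone points of order two, so it has a hyperbolic orbifold metric $g_P$, normalized as in Lemma 1. Let $\pi:\widetilde{\mathbb B}\to P$ be the projection, and put $t=|z|^2$. We use the following observation twice.

**(∗)** *A sequence tending to infinity has a subsequence that can be moved into a compact set by isometries of $\mathbb B$, with the following effect. At most one mirror stays fixed, and the others leave every compact set. Moreover $t\to1$, and $\pi$, read in orbifold charts, tends to a constant, smoothly on compact sets.*

Indeed, if the points stay at bounded distance from a mirror, take that mirror to be $\{y=0\}$. Otherwise rotate the points onto $\{y=0\}$. After a rotation of $x$, substitute
$$(x,y)\mapsto\Big(\frac{x+a}{1+ax},\frac{\sqrt{1-a^2}\,y}{1+ax}\Big),\qquad a\to1.$$
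This turns $y/x$ into $\sqrt{1-a^2}\,y/(x+a)$. Uniform convergence of the holomorphic lifts to orbifold charts implies smooth convergence, which proves (∗).

**Step 1: the metric $g_1=g_0+A\pi^*g_P$ for large $A$.** This is an orbifold Kähler metric on all of $\widetilde{\mathbb B}$.

Let $g_{FS}=\partial\bar\partial\log(1+|w|^2)$ on $P$. Put $j=g_{FS}/g_P$ and $q=|\partial j|_{g_{FS}}$. In an orbifold coordinate $s$ at a cone point, $j$ is $|s|^2$ times a positive smooth function. So $j$ and $q^2=|\partial j|^2_{g_P}/j$ are bounded. Set
$$\rho=\frac t{1-t},\qquad\theta=\frac A{A+\rho j},\qquad k=\rho+\theta(1+\rho).$$

Take a point off $P$ and the mirrors, rotate it to $(x,0)$, and use the coordinate $w=y/x$ in Lemma 1. Let $e_1$ be a $g_0$-unit multiple of $\partial_x$. Let $e_2$ be a multiple of $\partial_y$ that projects to a $g_P$-unit vector. Then $g_0=\operatorname{diag}(1,\rho j)$, and the coefficient of $Q_M$ is $\theta\rho$.

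The Christoffel symbols of $g_0$ are $(\delta_a^c\bar z_b+\delta_b^c\bar z_a)/(1-t)$. They give
$$M(e_1,e_1)=0,\qquad |M(e_1,e_2)|=\sqrt{j/t},\qquad |M(e_2,e_2)|=q.$$
Choose the phases of $e_1,e_2$ to make these entries nonnegative. Write $\alpha=\xi^{1\bar1}$, $\beta=\xi^{2\bar2}$ and $\gamma=\xi^{1\bar2}$. Lemma 1 gives
$$\begin{aligned}S_{g_1}&=2\alpha^2+2jk(\alpha\beta+|\gamma|^2)+4\theta q\sqrt{j\rho(1+\rho)}\,\beta\operatorname{Re}\gamma+(2A+2\rho^2j^2+\theta\rho q^2)\beta^2\\&=2\big(\alpha+\tfrac12jk\beta\big)^2+2\Big|\sqrt{jk}\,\gamma+\theta q\sqrt{\rho(1+\rho)/k}\,\beta\Big|^2+\Omega\beta^2,\end{aligned}$$
where
$$\Omega=2A+(2\rho-k)\Big(\frac{j^2(2\rho+k)}2+\frac{\theta\rho q^2}k\Big).$$
Now $2\rho-k=(\rho^2j-A)/(A+\rho j)\ge-1$, and this is negative only if $\rho j\le\sqrt{Aj}$. Also $2\rho+k\le4\rho+1$ and $\theta\rho\le k$. Thus $\Omega\ge2A-C(1+\sqrt A)$, with $C$ depending only on $g_P$.

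Take $A$ so large that $\Omega\ge A$. Then on each compact subset of $\widetilde{\mathbb B}$ there is $c_1>0$ with
$$S_{g_1}(\xi)\ge c_1(\alpha^2+\beta^2+j|\gamma|^2).\tag{5}$$
This includes points of $P$ and of the mirrors, by continuity: $e_1$ and $e_2$ span the fibre direction and its $g_1$-orthogonal complement, and their squared $g_1$-lengths are $1$ and $A+\rho j$. So $S_{g_1}(\xi)$ can vanish for $\xi\neq0$ only on the mirrors, with $\alpha=\beta=0$.

**Step 2: the far part of a tube.** *If $A$ is large, there are $R_1,\varepsilon_1>0$ with the following property. For each $H=H_i$ and all $0<\varepsilon\le\varepsilon_1$, the metric $g_1+\partial\bar\partial\psi^H_\varepsilon$ is negative on the part of the tube of $H$ at distance at least $R_1$ from $0$.*

Use coordinates $(x,y,y_0)$ on $V$ with $H=\{y=0\}$, and represent points on $\{m=-1\}$. Going to infinity in the tube means $r:=|x|^2\to\infty$. For $|y|\ge\frac12$ the claim follows from (∗), since the recentred metrics tend to $g_0$ as $r\to\infty$ and $\varepsilon\to0$.

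Suppose $0<|y|\le\frac12$, so that (4) applies. Put $a=dx/x$, $b=dy/y$ and $c=b-a$. Use the coordinate $\zeta=\log w$ on $P$, where $w=y/x$. Near the cone point $w=0$ we have $G\asymp|w|$ and $\Gamma_P=\frac12+O(|w|)$.

Apply Lemma 1 to the reduced metric $g=g_0+\partial\bar\partial\psi_\varepsilon^H$. Here $N=1+\varepsilon|y|/4$ and $m_0:=|y_0|^2=N+r+\Theta$. On $Z^\perp$ we have $\bar y_0\,dy_0=ra+\Theta b$. Lemma 2 therefore gives
$$T=r|a|^2+\kappa\Theta|b|^2-\frac{|ra+\Theta b|^2}{m_0},\qquad M=a^2-\kappa b^2+\Gamma_Pc^2,\qquad\Delta:=|c|_g^{-2}=\frac{r\Theta}{r+\Theta}.$$
In this step put $\theta=AG/(AG+\Delta)$ and $\beta=\xi(c,c)$, and factor $M=l_1l_2$. Compute determinants in the basis $(a,b)$, or equivalently $(a,c)$. Since $S_{\hat g}\ge0$, formulas (1) and (2) give
$$S_{g+A\pi^*g_P}\ge\frac2NT(\xi)^2+\theta\Delta|\xi(l_1,l_2)|^2+2AG^2\beta^2+2\Delta\Lambda\,\delta(\xi),\tag{6}$$
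where
$$\Lambda=\frac{\det T}{N\Delta}-\theta|\det M|=\Big(1-\frac N{m_0}\Big)\Big(\kappa-\frac{(1-\kappa)\Theta}N\Big)-\theta\,|\kappa-\Gamma_P(1-\kappa)|.$$
For large $r$ and small $\varepsilon$ we have $\Theta/N\le\frac13$, $N/m_0\le2/r$ and $|\Gamma_P-\frac12|\le\frac1{10}$. The last absolute value in $\Lambda$ is then at most $\kappa-\frac25(1-\kappa)$, a number that is at least $\frac3{10}$. Hence
$$\Lambda\ge\frac{1-\kappa}{15}+\frac{3(1-\theta)}{10}-\frac2r.\tag{7}$$
If $\Lambda>0$, then (6) proves negativity, because $T$ is definite.

If $\Lambda\le0$, then (7) gives $1-\kappa\le30/r$ and $1-\theta\le7/r$. For large $r$, (4) then forces $\Delta\le\Theta\le2|y|^2$. So $2G^2\ge c_2\Delta/r$, where $c_2>0$ depends only on $g_P$. When $\delta(\xi)\ge0$, the right side of (6) is therefore at least
$$\frac\Delta r\Big(rT(\xi)^2+\frac r2|\xi(l_1,l_2)|^2+c_2A\beta^2-4\delta(\xi)\Big).\tag{8}$$
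In the basis $(a,c)$ we now have $T=\operatorname{diag}(N,\Theta)+o(1)$ and $M\to-(2a+\frac12c)\,c$ as $r\to\infty$, uniformly in $A$ and $\varepsilon$. Choose the factors with $l_1\to-2a-\frac12c$ and $l_2\to c$. Then $T(\xi)$, $\xi(l_1,l_2)$ and $\beta$ control all the entries of $\xi$. So for large $r$ and an absolute constant $C_0$,
$$\delta(\xi)\le C_0\big(T(\xi)^2+|\xi(l_1,l_2)|^2+\beta^2\big).$$
Thus (8) is positive once $c_2A>4C_0$ and $r$ is large.

Finally, $\kappa\to\frac12$ as $y\to0$. So for large $r$ we have $\Lambda\ge\frac1{40}$ near $H$. Since $\Delta\ge\det T/N$, the right side of (6) is at least $B_T/(40N)$ there. This bound extends to $H$ by continuity, which completes Step 2.

Fix $A$ as required by Steps 1 and 2. Enlarge $R_1$ so that the tubes are disjoint beyond it.

**Step 3: a negative metric on all of $\widetilde{\mathbb B}$.** Near the strict transform of $H_i=\{y=0\}$, use the orbifold chart $(x,s)\mapsto z=(x,xs^2)$. Put $f_0(x)=|x|/\sqrt{1-|x|^2}$. Choose a smooth strictly subharmonic function $f$ on the disc that equals $f_0$ outside a compact set. A regularized maximum of $f_0$ and $1+|x|^2$ will do.

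Let $\chi_1$ be a compactly supported radial cutoff equal to $1$ up to distance $R_1$. Choose a smooth compactly supported function $b_0$ on the orbifold that equals $|s|^2\big(f(x)-(1-\chi_1(x,0))f_0(x)\big)$ near each strict transform. Put
$$\Psi_\varepsilon=(1-\chi_1)\sum_i\psi^{H_i}_\varepsilon+\varepsilon b_0,\qquad g^\varepsilon=g_1+\partial\bar\partial\Psi_\varepsilon.$$
By (3), $\partial_\varepsilon\Psi_\varepsilon|_{\varepsilon=0}=|s|^2f(x)+O(|s|^4)$. A potential for $g_1$ has the form $-\log(1-|x|^2)+\mathrm{const}\cdot|s|^2+O(|s|^4)$. So at $s=0$, for nonzero $\xi$ with zero diagonal entries,
$$\partial_\varepsilon S_{g^\varepsilon}(\xi)|_{\varepsilon=0}=2f_{x\bar x}|\xi^{x\bar s}|^2>0.$$

Fix a compact set containing the supports of $\chi_1$ and $b_0$. By (5), $S_{g^0}\ge0$ on the unit tensors over this set. We have just shown that its $\varepsilon$-derivative is positive at every zero. By compactness, $g^\varepsilon$ is negative there for small $\varepsilon>0$. Outside this set, Step 2 applies in the tubes and (5) applies off them. Fix such an $\varepsilon\le\min(\varepsilon_0,\varepsilon_1)$.

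**Step 4: matching at infinity.** The $\partial\bar\partial$-lemma on $P$ gives $g_P=c_3g_{FS}+\partial\bar\partial\phi$, with $\phi$ smooth on the orbifold. Away from $P$ we therefore have $A\pi^*g_P=\partial\bar\partial\Phi_A$, where $\Phi_A=A(c_3\log t+\phi\circ\pi)$.

Let $\tau:\mathbb R\to[0,1]$ be smooth, equal to $0$ below $1$ and to $1$ above $2$. Put $\tau_D=\tau(d(0,\cdot)/D)$. At distance at least $D$ from $0$, replace $g^\varepsilon$ by
$$g_0+\partial\bar\partial\Big((1-\tau_D)\Phi_A+\sum_i\psi^{H_i}_{\varepsilon+\tau_D(\varepsilon_0-\varepsilon)}\Big).$$
This has the required form outside a compact set.

Suppose it fails to be negative at some point for arbitrarily large $D$. These points tend to infinity, so we can recentre them by (∗). Along a subsequence, $\Phi_A$ and $\tau_D$ converge smoothly to constants. The forms therefore converge to $g_0$, or to $g_0+\partial\bar\partial\psi^H_{\varepsilon'}$ with $\varepsilon'\in[\varepsilon,\varepsilon_0]$. Both limits are negative, the second by Lemma 3. This contradicts openness. ∎

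## 4. Twelve lines

Let $F=\mathbb Q(\varphi)$, where $\varphi^2=\varphi+1$. Its real embeddings $\nu',\nu$ are labelled so that $\nu'(\varphi)>1$ and $|\nu(\varphi)|<1$. Let $e_i$, $i\in\mathbb Z/3$, be the standard basis of $F^3$. For an integer $k\ge1$, define three **pencils**
$$\mathcal P_i=\{e_i,\ e_{i+1}\}\cup\{e_{i+1}+\varphi^{k+j}e_i: j=0,1,2\}.$$
Their union $\mathcal S$ has twelve elements. For large $k$, which we now fix, it has three properties.

**(S1)** Any two members of a pencil form a $\mathbb Z[\varphi]$-basis of the module it spans. Indeed, the differences of $0,1,\varphi,\varphi^2$ are units.

**(S2)** Three distinct members of $\mathcal S$ are dependent only if they lie in one pencil. Indeed, the plane spanned by $\mathcal P_i$ contains no other member of $\mathcal S$. A triple with no two members in a common pencil has determinant $\pm(1+\varphi^l)\ne0$ for some $l$.

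**(S3)** If $a,b$ lie in no common pencil, the normalized Euclidean inner product of $\nu(a)$ and $\nu(b)$ is less than $\eta$ in absolute value. Indeed, these vectors tend to distinct basis vectors as $k\to\infty$.

For $a\in\mathcal S$, let $\lambda_a\subset\mathbb P^2(\mathbb C)$ be the line $\sum\nu'(a_i)X_i=0$. By (S2), the arrangement has three fivefold points $p_0,p_1,p_2$, and its other intersections are double points.

Choose a real line $\lambda_\infty$ missing all the intersection points, and write $\mathbb C^2=\mathbb P^2\setminus\lambda_\infty$. Let $U\subset\mathbb C^2$ be a Euclidean ball about the origin containing all these points. Let $\widetilde U$ be its blow-up at the $p_i$, with exceptional curves $E_i$. Give it orbifold order two along the twelve strict transforms.

**Lemma 5.** *If $U$ is large, the image of $\pi_1^{\rm orb}(E_0)$ in $\pi_1^{\rm orb}(\widetilde U)$ has order at most $16$.*

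*Proof.* First take $U=\mathbb C^2$ and consider the fibration by lines through $p_0$. Over the complement of finitely many points, the complement of the arrangement is a fibre bundle. The fundamental group of this bundle surjects onto $\pi_1^{\rm orb}(\widetilde U)$. So the image $K_0$ of the fundamental group of a general punctured fibre is normal.

A general fibre meets the seven lines with labels outside $\mathcal P_0$, so $K_0$ contains all their meridians. On $E_1$, five meridians have product one, and four of them belong to these seven lines. Hence $K_0$ contains the meridians of $\lambda_{e_1}$. Using $E_2$, it also contains those of $\lambda_{e_0}$.

Each of the other three lines of $\mathcal P_0$ meets the seven lines and $\lambda_\infty$ in eight distinct points. A punctured neighbourhood of its strict transform, with these eight lines removed, is thus the product of a punctured disc and a general punctured fibre. So a meridian of this line centralizes $K_0$. By normality, all its meridians do.

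The image of $\pi_1^{\rm orb}(E_0)$ is therefore generated by elements $a_1,a_2,a_3,b,b'$ of square one, such that $a_1a_2a_3bb'=1$ and each $a_i$ commutes with $b$ and $b'$. Then $bb'$ commutes with $b$, so $b$ and $b'$ are central. The quotient by them has order at most four. This proves the bound for $\mathbb C^2$.

Only finitely many relations were used. Their homotopies lie over any sufficiently large ball. ∎

Fix such a $U$. Choose a symmetric matrix $h'$ over $\mathbb Z[\varphi]$ with the following properties.

**(H1)** $\nu(h')$ is positive definite, and (S3) holds for this inner product.

**(H2)** $\nu'(h')$ has signature $(2,1)$. In the coordinates $X_i=h'(\cdot,e_i)$, its ball $\mathbb B'$ of negative complex lines contains $\overline U$.

Both conditions are open and invariant under positive scaling. The identity matrix satisfies the first. The inverse matrix of a form defining a larger Euclidean ball satisfies the second. Since $F$ is dense in $\mathbb R^2$, we can satisfy both over $F$ and then clear denominators. The mirror of $a\in\mathcal S$ in $\mathbb B'$ is $\lambda_a\cap\mathbb B'$.

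## 5. Two conjugate ball quotients

Let $\mathcal O=\mathbb Z[\zeta_5]\supset\mathbb Z[\varphi]$. Let $J$ be the Jacobian of $y^2=x^5+1$, a principally polarized abelian surface with an action of $\mathcal O$. All polarizations below induce complex conjugation on $\mathcal O$.

To a polarized abelian sixfold $\mathcal A$ with an $\mathcal O$-action, attach the rank three Hermitian lattice
$$L(\mathcal A)=\operatorname{Hom}_{\mathcal O}(H_1(J,\mathbb Z),H_1(\mathcal A,\mathbb Z)),\qquad h(x,y)=y^\dagger x\in\mathcal O.$$
The space $L(\mathcal A)\otimes\mathbb R$ is the orthogonal sum of the complex-linear maps, where $h$ is positive, and the antilinear maps, where $h$ is negative. This has two consequences.

- $\operatorname{Hom}_{\mathcal O}(J,\mathcal A)$ consists of the lattice vectors orthogonal to the negative part.
- Over each real place of $F$, exactly one embedding of $\mathcal O$ is absent from $\operatorname{Lie}J$. Its multiplicity in $\operatorname{Lie}\mathcal A$ is the dimension of the negative part at that place.

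Regard $h'$ as a Hermitian form on $L'=\mathcal O^3$. For $n\ge3$, let $\Gamma'$ be the principal congruence subgroup of level $n$ in $U(L')$. It is torsion-free, and $h'$ is anisotropic by (H1). So $X'=\Gamma'\backslash\mathbb B'$ is a smooth projective surface.

This surface carries the standard polarized abelian scheme with $\mathcal O$-action and constant $n$-torsion [Sh, KR]. The fibre at $z'\in\mathbb B'$ has lattice $L'$ and negative part $z'$.

Choose $\sigma\in\operatorname{Aut}(\mathbb C)$ with $\sigma(\sqrt5)=-\sqrt5$, and put $X=(X')^\sigma$.

**Lemma 6.** *There is an integral Hermitian $\mathcal O$-lattice $(L,h)$, of signature $(2,1)$ at $\nu$ and $(3,0)$ at $\nu'$, with these properties.*

1. *$X=\Gamma\backslash\mathbb B$, where $\mathbb B$ is the ball of $L$ at $\nu$, and $\Gamma\subset U(L)$ acts trivially on $L/nL$.*
2. *There is an isomorphism $\iota:L'/nL'\to L/nL$ such that, whenever $z'\in\mathbb B'$ and $z\in\mathbb B$ lie over conjugate points, some isometry $L'\cap z'^\perp\to L\cap z^\perp$ is compatible with $\iota$.*

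*Proof.* Conjugate both $J$ and the abelian scheme by $\sigma$. This gives a local system of Hermitian lattices on $X$, with fibre $L$. The embeddings occurring in the Lie algebras are composed with $\sigma$. So the negative part is now a line at the place $\sigma\nu'=\nu$.

The negative line defines a period map from the universal cover of $X$ to $\mathbb B$. We extend $\nu$ to $\mathcal O$ so that this map is holomorphic. Its differential is the Kodaira–Spencer map. That map is algebraic and is injective for $X'$, so it is injective for $X$.

The period map is thus an equivariant local biholomorphism. The pullback of $g_0$ is complete because $X$ is compact. Hence the period map is a covering, and so an isomorphism. The $n$-torsion remains constant, which proves part 1.

Conjugation identifies $\operatorname{Hom}_{\mathcal O}(J,\mathcal A)$ with $\operatorname{Hom}_{\mathcal O}(J^\sigma,\mathcal A^\sigma)$. It preserves $y^\dagger x$ and commutes with restriction to the constant $n$-torsion. This proves part 2. ∎

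For $a\in\mathcal S$ define
$$\mathcal V'_a=\{x\in L':x\equiv a\bmod n,\ h'(x,x)=h'(a,a)\},$$
$$\mathcal V_a=\{x\in L:x\equiv\iota(a)\bmod n,\ h(x,x)=h'(a,a)\}.$$
We say that the mirrors of these vectors have **label** $a$. They form locally finite families, which descend to divisors $D'_a\subset X'$ and $D_a\subset X$. By Lemma 6, $D_a=(D'_a)^\sigma$.

**Lemma 7.** *Given $R>0$, the following hold for all large $n$.*

1. *The only vector of $\mathcal V'_a$ whose mirror meets $\overline U$ is $a$.*
2. *If the mirrors of $x\in\mathcal V_a$ and $y\in\mathcal V_b$ meet a common ball of radius $R$ in $\mathbb B$, then $h(x,y)=h'(a,b)$.*
3. *The labelled mirrors meeting a ball of radius $R$ in $\mathbb B$ have distinct labels, are pairwise transverse, and pass through a common point.*
4. *At an intersection point in $\mathbb B$, the labels are either a full pencil or two vectors in no common pencil.*

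*Proof.* (1) Such a vector has fixed norm. At $\nu$ the form is definite. At $\nu'$ the vector is orthogonal to a negative line in a fixed compact set. So it is bounded at both places, independently of $n$. Being congruent to $a$, it equals $a$ for large $n$.

(2) The mirrors of $a$ and $b$ meet in $\mathbb B'$. Lemma 6 therefore provides $x_0\in\mathcal V_a$ and $y_0\in\mathcal V_b$ with $h(x_0,y_0)=h'(a,b)$. Hence
$$h(x,y)-h'(a,b)\in n\mathcal O.$$
The ratio $|h(x,y)|/\sqrt{h'(a,a)h'(b,b)}$ is at most $\cosh2R$ at $\nu$. It is at most $1$ at $\nu'$, by Cauchy–Schwarz. These bounds are independent of $n$. A nonzero element of $n\mathcal O$ has absolute value at least $n$ in some embedding, so the difference vanishes for large $n$.

(3) By (2), the vectors concerned have the same Gram matrix as their labels. If $x$ and $y$ have the same label, then $x-y$ has norm zero. So $x=y$, since $h$ is definite at $\nu'$. If their labels differ, their Gram matrix is positive definite at $\nu$ by (H1). So their mirrors cross at a point of $\mathbb B$.

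Three independent labels would give a positive definite $3\times3$ Gram matrix at $\nu$. This is impossible, because $h$ has signature $(2,1)$ there. By (S2), any three labels $a,b,c$ therefore lie in a pencil. Write $c=\alpha a+\beta b$. If $x,y,z$ are the corresponding vectors, then $z-\alpha x-\beta y$ has norm zero and hence vanishes. So the three mirrors are concurrent.

(4) Suppose the mirrors of $x\in\mathcal V_a$ and $y\in\mathcal V_b$ cross, with $a,b\in\mathcal P_i$. By (S1), each $c\in\mathcal P_i$ equals $\alpha a+\beta b$ with $\alpha,\beta\in\mathbb Z[\varphi]$. Then $\alpha x+\beta y\in\mathcal V_c$, and its mirror passes through the same point. Together with the proof of (3), this proves (4). ∎

## 6. Proof of Theorem A

**The metric.** By Lemma 7, the mirrors through an intersection point in $\mathbb B$ form one of finitely many configurations. Up to isometry, these are determined by submatrices of $\nu(h')$, so they do not depend on $n$.

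Choose a model metric for each configuration. For double points use Lemma 3, which applies by (H1). For fivefold points use Proposition 4. Choose $R_0\ge2$ so that, beyond distance $R_0-1$ from its centre, every model has disjoint tubes and metric $g_0+\partial\bar\partial\sum\psi^H_{\varepsilon_0}$. Now fix $n$ as in Lemma 7, with $R=3R_0$.

Lemma 7(3) has three consequences.

- The balls of radius $R_0$ about distinct intersection points are disjoint.
- A tube meeting such a ball belongs to a mirror through its centre.
- Tubes overlap only inside these balls.

Use the models inside the balls and $g_0+\partial\bar\partial\sum\psi^H_{\varepsilon_0}$ outside them. Since $\Gamma$ permutes the balls freely, this can be done equivariantly.

Let $\widetilde X$ be the blow-up of $X$ at the fivefold points, with orbifold order two along the strict transforms of the $D_a$. We have constructed a negative orbifold metric on $\widetilde X$.

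**A manifold cover.** We use the following result of Stover and Toledo [ST, Theorem 1.2 and §2].

> Let $X_0$ be a smooth compact ball quotient by a congruence arithmetic lattice of simple type, and let $D$ be a totally geodesic divisor. Then the line bundle of $D$ becomes a square on a finite étale cover of $X_0$.

The divisors $D_a$ are pulled back from the quotient of $\mathbb B$ by the full level $n$ subgroup of $U(L)$. So all twelve line bundles are squares on some connected finite étale cover $X_1\to X$. Let $\widetilde X_1\to\widetilde X$ be the induced cover.

Normalize $\widetilde X_1$ in the compositum of the twelve resulting double covers. The Galois group is $(\mathbb Z/2)^{\mathcal S}$, with basis $\mu_a$. The inertia along the strict transform of $D_a$ is generated by $\mu_a$. The inertia along an exceptional curve with labels $\mathcal P_i$ is generated by $s_i=\sum_{a\in\mathcal P_i}\mu_a$.

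Let $Y$ be the quotient of this normalization by $\langle s_0,s_1,s_2\rangle$. It is a cover of $\widetilde X_1$ with group
$$\mathcal G=(\mathbb Z/2)^{\mathcal S}/\langle s_0,s_1,s_2\rangle,$$
branched only along the strict transforms. Every nonzero element of $\langle s_0,s_1,s_2\rangle$ has $5$, $8$ or $9$ nonzero coordinates. So any two distinct $\mu_a,\mu_b$ remain independent in $\mathcal G$.

The branch divisor has normal crossings, so $Y\to\widetilde X_1$ is locally an orbifold chart. Thus $Y$ is a smooth projective surface, and the negative metric pulls back to it. This proves part 1.

Let $W$ be a component of the preimage of an exceptional curve. It is smooth, and its Galois group over that curve is generated by the five inertia elements. This group has order $16$. Hence $\chi(W)=16(2-\frac52)=-8$, and $W$ has genus five.

**The conjugate surface.** Apply $\sigma^{-1}$ to the construction. We obtain a finite étale cover $X_1'\to X'$ and a $\mathcal G$-cover $Y'\to\widetilde X_1'$. Here $\widetilde X_1'$ is the blow-up at the points lying on all five divisors of a pencil. The cover is an orbifold covering, with order two along the strict transforms of the $D'_a$.

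By Lemma 7(1), the universal covering $\mathbb B'\to X'_1$ induces a local isomorphism of orbifolds $\widetilde U\to\widetilde X'_1$. It maps $E_0$ isomorphically onto an exceptional curve. Let $W'\subset Y'$ be a component above that curve, and take $W=(W')^\sigma$. The composite
$$\pi_1^{\rm orb}(E_0)\longrightarrow\pi_1^{\rm orb}(\widetilde U)\longrightarrow\pi_1^{\rm orb}(\widetilde X'_1)\longrightarrow\mathcal G$$
has image of order $16$ and kernel $\pi_1(W')$. By Lemma 5, the first map already has this kernel. Since $\pi_1(Y')$ is a subgroup of $\pi_1^{\rm orb}(\widetilde X'_1)$, the map $\pi_1(W')\to\pi_1(Y')$ is trivial.

So $W'$ lifts to the universal cover of $Y'$. The lift has positive Kähler area, so that cover is not contractible. This proves part 3.

Every finite étale cover of $Y'$ restricts to a trivial cover of $W'$. This statement is algebraic, so it also holds for $W\subset Y$. By the Riemann existence theorem, the image of $\pi_1(W)$ dies in every finite quotient of $\pi_1(Y)$.

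On the other hand, the universal cover of $Y$ is contractible by part 1. By the same area argument, $W$ does not lift to it. So the image of $\pi_1(W)$ is nontrivial. It is infinite because $\pi_1(Y)$ is torsion-free. This proves part 2. ∎

## 7. Proof of Theorem B

We use the lattice $\Gamma$ above. The mirrors of $e_0,e_1,e_2$ form a triangle in $\mathbb B'$. Its image in $X'$ lifts to a closed triangle of curves in every finite cover. The same therefore holds for the conjugate triangle $C_0\cup C_1\cup C_2\subset X$. The curves $C_i$ are embedded, by Lemma 7(3).

Lift this triangle to a chain of mirrors $H_0,H_1,H_2,\gamma H_0$ in $\mathbb B$, with $\gamma\in\Gamma$ and with consecutive mirrors meeting above the three chosen vertices. The stabilizers $\Lambda_i$ of the $H_i$ are quasiconvex surface groups. Every such chain starting at $H_0$ ends at $\gamma_0\gamma_1\gamma_2\gamma H_0$ for some $\gamma_i\in\Lambda_i$, and every choice of the $\gamma_i$ occurs.

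Hence the triangle closes in the cover given by a normal subgroup $\Gamma_1\lhd\Gamma$ exactly when $\gamma\in\Lambda_2\Lambda_1\Lambda_0\Gamma_1$. This holds for every $\Gamma_1$ of finite index. It fails for $\Gamma_1=1$: by Lemma 7(2) and (H1), a closed triangle would have a positive definite Gram matrix at $\nu$.

So $\Lambda_2\Lambda_1\Lambda_0$ is not closed in the profinite topology. Minasyan [Mi] proved that if all quasiconvex subgroups of a hyperbolic group are separable, then every finite product of them is closed. Therefore $\Gamma$ has a non-separable quasiconvex subgroup. ∎
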